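\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Szeg\H o projection on worm domains]{Sharp Sobolev regularity of the Szeg\H o projection on smooth and model worm domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

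\begin{abstract}
Let $S$ be the Szeg\H o projection, for surface measure, of the smooth bounded worm domain $\Omega_\beta$, and let $\nu=\frac{\pi}{2\beta-\pi}$. We prove that $S$ is bounded on $W^{s,2}(b\Omega_\beta)$ if and only if $|s|<\nu$.

We also prove that, for $1<p<\infty$, the operator $S$ maps $C^\infty(b\Omega_\beta)$ into $W^{s,p}(b\Omega_\beta)$ if and only if $s+\frac12-\frac1p<\nu$. Hence $S$ is not globally regular on any worm, and it is unbounded on $L^p$ when $|\frac12-\frac1p|\ge\nu$.

For the Szeg\H o projection on the distinguished boundary of the model worm $D_\beta$ we find all the spaces $W^{s,p}$ on which it is bounded. This completes results of Monguzzi and Peloso.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The subject of this paper is the Szeg\H o projection of the worm domain
$$
\Omega_\beta=\Big\{(z_1,z_2)\in\bbC^2:\ \big|z_1-e^{i\log|z_2|^2}\big|^2<1-\phi(\log|z_2|^2)\Big\},\qquad \beta>\tfrac\pi2,
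$$
and of its unbounded model
$$
D_\beta=\Big\{(z_1,z_2)\in\bbC^2:\ \Re\big(z_1e^{-i\log|z_2|^2}\big)>0,\ \big|\log|z_2|^2\big|<\mu\Big\}.
$$
Here and throughout
$$
\mu=\beta-\frac\pi2,\qquad \nu=\frac{\pi}{2\mu}=\frac{\pi}{2\beta-\pi},
$$
and $\phi\ge0$ is any smooth, even, convex function with zero set $[-\mu,\mu]$. The domain $\Omega_\beta$, due to K. Diederich and J.E. Forn\ae ss \cite{DF}, is smooth, bounded and pseudoconvex. It is strongly pseudoconvex outside the annulus $\cA=\{z_1=0,\ |\log|z_2|^2|\le\mu\}$; see \cite{KP}.

Following work of C. Kiselman \cite{Ki}, D. Barrett \cite{Ba} showed that the Bergman projection of $\Omega_\beta$ is unbounded on $W^{s,2}$ for $s\ge\nu$. M. Christ \cite{Ch2} then proved that it does not preserve $C^\infty(\overline{\Omega_\beta})$. Negative results for $p\ne2$ are in \cite{BSa}. The positive results that come from Diederich--Forn\ae ss exponents \cite{BC} do not reach Barrett's value $\nu$.

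Much less is known about the Szeg\H o projection. Its regularity on a biholomorphic copy of $D_\beta$ was established in \cite{M,MP2}. For $\beta>\pi$, A. Monguzzi and M.M. Peloso \cite{MP1} studied the projection $\sP$ on the distinguished boundary $d_b(D_\beta)$. They proved that $\sP$ is bounded on $L^p$ exactly when $|\frac12-\frac1p|<\frac\nu2$, and on $W^{s,2}$, $s\ge0$, exactly when $s<\frac\nu2$. On $W^{s,p}$, $s>0$, they found the necessary condition $|s+\frac12-\frac1p|\le\frac\nu2$, with strict inequality for $p\ge2$, and they posed the case of $\Omega_\beta$ as their final goal. For $\Omega_\beta$, L. Lanzani and E.M. Stein \cite{LS} announced that for each $p\ne2$ there is some $\beta$ for which $L^p$ boundedness fails. We are not aware of a published proof, or of a sharp result on $\Omega_\beta$; see the survey \cite{MP3}.

\medskip

We now state our results. We denote by $S$ the orthogonal projection of $L^2(b\Omega_\beta,d\sigma)$ onto the Hardy space $H^2(b\Omega_\beta)$, where $d\sigma$ is surface measure. The spaces $W^{s,p}$, with $s\in\bbR$ and $1<p<\infty$, are the Bessel potential spaces. An operator is called bounded on $W^{s,p}$ if the norm inequality holds for smooth compactly supported functions.

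\begin{theorem}\label{t:model}
Let $\beta>\pi$. Then $\sP$ is bounded on $W^{s,p}(d_b(D_\beta))$ if and only if
\begin{equation}\label{range}
\Big|\frac12-\frac1p\Big|<\frac\nu2\qquad\text{and}\qquad\Big|s+\frac12-\frac1p\Big|<\frac\nu2 .
\end{equation}
\end{theorem}

This contains the three theorems of \cite{MP1}, and shows that the necessary condition found there is not sufficient when $p<2$. The other two theorems concern the smooth worm, for every $\beta>\frac\pi2$ and every $\phi$.

\begin{theorem}\label{t:L2}
The projection $S$ is bounded on $W^{s,2}(b\Omega_\beta)$ if and only if $|s|<\nu$.
\end{theorem}

\begin{theorem}\label{t:smooth}
The projection $S$ maps $C^\infty(b\Omega_\beta)$ into $W^{s,p}(b\Omega_\beta)$ if and only if
$$
s+\frac12-\frac1p<\nu .
$$
There is a single $u\in C^\infty(b\Omega_\beta)$ such that $Su\notin W^{s,p}$ whenever $s+\frac12-\frac1p\ge\nu$. Consequently, $S$ is unbounded on $W^{s,p}(b\Omega_\beta)$ if $|s+\frac12-\frac1p|\ge\nu$.
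\end{theorem}

Thus $S$ has no loss of derivatives in the $L^2$ scale below the exponent $\nu$, and at $\nu$ no amount of smoothness of the datum is enough. Taking $s=0$ gives the result announced in \cite{LS}, with an explicit range. In fact, for $\beta>\frac{3\pi}2$ the projection of a smooth function need not lie in $L^{2/(1-2\nu)}$. We do not prove that $S$ is bounded on $W^{s,p}(b\Omega_\beta)$ when $p\neq2$ and $|s+\frac12-\frac1p|<\nu$.

The proofs for $\Omega_\beta$ use J.J. Kohn's microlocal estimates \cite{Ko1} and commutation with a transversal derivative, in the spirit of \cite{BSt}. The use of data concentrating at $\cA$ goes back to Barrett. The reduction to two real variables, with a Dirichlet problem on $[-\mu,\mu]$ as the limiting model, is an idea of Christ \cite{Ch2}. We use two further observations. First, the commutator is absorbed as long as $s^2$ is below the first Dirichlet eigenvalue, which is $\nu^2$. Second, if one tests the equation against the solution reflected across the first eigenspace, the effect of the ends of $\cA$ has a favorable sign. This is what gives the endpoint in Theorem \ref{t:smooth}.

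Section \ref{s:MF} contains the proof of Theorem \ref{t:model}. In Section \ref{s:Hardy} we describe $S$ near $\cA$ and state the main estimate, Theorem \ref{t:main}. The negative parts of Theorems \ref{t:L2} and \ref{t:smooth} are proved in Section \ref{s:irr}, and the positive parts in Section \ref{s:reg}. Theorem \ref{t:main} is proved in Section \ref{s:proof}, independently of Sections \ref{s:irr} and \ref{s:reg}.

\section{Mellin--Fourier multipliers on Sobolev spaces}\label{s:MF}

In this section $\beta>\pi$, so that $\nu<1$. Let $\bbT=\bbR/2\pi\mathbb Z$. The set $d_b(D_\beta)$ consists of the two cylinders $\{(\rho e^{\pm i\beta},e^{\pm\mu/2+i\theta})\}$, $(\rho,\theta)\in\bbR\times\bbT$, and we use the norm of $W^{s,p}(\bbR\times\bbT)$ on each. Removing $\rho=0$ leaves four half-cylinders $E_1,\dots,E_4$, each identified with $(0,\infty)\times\bbT$.

We use \cite[Theorem 3.3]{MP1} in the following form. Up to a nonzero constant, each block $\sP_{k,l}=\chi_{E_k}\sP\chi_{E_l}$ is the Mellin--Fourier multiplier that multiplies $\rho^{-1/2+i\xi}e^{ij\theta}$ by
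\begin{equation}\label{mult}
b_1(\pi\xi)\,b_2\big(2\mu(\xi-\tfrac j2-\tfrac14)\big),\qquad b_1,b_2\in\{\sech,\ 1+\tanh,\ 1-\tanh\}.
\end{equation}

\begin{lem}\label{l:flow}
Let $a>0$, $\kappa\in\{0,1\}$, $|s|\le1$, and let $b$ be $\sech$ or $\tanh$. Assume that $|\frac12-\frac1p|$ and $|s+\frac12-\frac1p|$ are less than $\frac{\pi}{2a}$. Then the multiplier $b\big(a(\xi-\kappa(\frac j2+\frac14))\big)$ is the restriction to functions supported in $\rho\ge0$ of an operator bounded on $W^{s,p}(\bbR\times\bbT)$.
\end{lem}

\begin{proof}
The group $\Phi_uf(\rho,\theta)=e^{u/2-i\kappa u/4}f(e^u\rho,\theta-\frac{\kappa u}{2})$ has multiplier $e^{iu(\xi-\kappa(j/2+1/4))}$. So the two operators are
$$
\frac1{2a}\int_\bbR\frac{\Phi_u\,du}{\cosh\frac{\pi u}{2a}},\qquad\qquad
\frac1{2ai}\,\mathrm{p.v.}\!\int_\bbR\frac{\Phi_u\,du}{\sinh\frac{\pi u}{2a}} .
$$
The operators $e^{-u(1/2-1/p)}\Phi_u$ are isometries of $L^p$. They commute with $\p_\theta$, and $\p_\rho\Phi_u=e^u\Phi_u\p_\rho$. By interpolation and duality,
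$$
\|\Phi_u\|_{W^{s,p}\to W^{s,p}}\lesssim e^{u(\frac12-\frac1p)}+e^{u(s+\frac12-\frac1p)} .
$$
Hence both integrals converge absolutely, apart from a multiple of $\mathrm{p.v.}\int_{-1}^1\Phi_u\frac{du}u$.

Inserting a factor $e^{cu}$ in this last integral changes its kernel by a bounded function. It is therefore bounded on $L^p$, by transference of the truncated Hilbert transform \cite{CW}. The commutation relations give boundedness on $W^{1,p}$. Interpolation and duality give all $|s|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:model}]
Condition \eqref{range} implies $-\frac1{p'}<s<\frac1p$. In this range, multiplication by the characteristic function of $\{\rho>0\}$ is bounded on $W^{s,p}$ \cite{St}. Lemma \ref{l:flow}, with $(a,\kappa)=(\pi,0)$ and $(2\mu,1)$, now shows that every block is bounded.

For the converse let $f\in C_c^\infty(E_1)$ be nonnegative, nonzero, independent of $\theta$ and supported close to $\rho=1$. Its Mellin transform is entire, decreases rapidly on horizontal lines, and is nonzero at $\xi=\frac14\pm\frac{i\nu}2$. For $j=0$ these two points are simple poles of \eqref{mult}, and there are no other poles with $|\Im\xi|<\min(\frac12,\frac{3\nu}2)$. Shifting the contour in the inversion formula gives, on $E_1$,
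$$
\sP f\sim c_0\,\rho^{\frac{\nu-1}2+\frac i4}\quad(\rho\to0),\qquad
\sP f\sim c_\infty\,\rho^{-\frac{\nu+1}2+\frac i4}\quad(\rho\to\infty),
$$
with $c_0c_\infty\ne0$.

Let $\psi\in C_c^\infty(0,\infty)$ be a derivative of high order of a test function, not orthogonal to either of these two powers. The families $\lambda^{s+1/p'}\psi(\lambda\rho)$, as $\lambda\to\infty$, and $\lambda^{1/p'}\psi(\lambda\rho)$, as $\lambda\to0$, are bounded in $W^{-s,p'}$ and tend to $0$ as distributions. So they tend to $0$ weakly in $W^{-s,p'}$. Their pairings with $\sP f$ have size $\lambda^{s+\frac12-\frac1p-\frac\nu2}$ and $\lambda^{\frac12-\frac1p+\frac\nu2}$, respectively. Thus $\sP f\in W^{s,p}$ forces
$$
s+\tfrac12-\tfrac1p<\tfrac\nu2,\qquad \tfrac12-\tfrac1p>-\tfrac\nu2 .
$$
Since $\sP$ is self-adjoint, boundedness also implies these inequalities for $(-s,p')$. Together they are \eqref{range}.
\end{proof}

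In \cite{MP1} the norm is a sum over the four half-cylinders, with $s\ge0$. The theorem holds with that convention too. Under \eqref{range} the norms are equivalent, and for $s\geq 0$ the converse uses only test functions supported in the open set $E_1$.

\section{The Hardy space $H^2(b\Omega_\beta)$ near the annulus}\label{s:Hardy}

Let $(\mathsf n_1,\mathsf n_2)\in\bbC^2$ be the outer unit normal, and put $\bar L=\mathsf n_2\p_{\bar z_1}-\mathsf n_1\p_{\bar z_2}$. Then $H^2(b\Omega_\beta)$ is the kernel of $\bar L$ in $L^2$. Since $\bar Lf\,d\sigma$ is a constant multiple of $d(f\,dz_1\wedge dz_2)$, we have $\bar L^*=-L$. We use two known facts.
\begin{itemize}
\item[(K1)] The operator $\bar L$ has closed range in $L^2$ \cite{BSh,Ko2}.
\item[(K2)] Let $\zeta,\zeta'$ be smooth, with $\zeta'=1$ near $\supp\zeta$ and $\supp\zeta\cap\cA=\emptyset$. For $s\ge0$, $u\in L^2$ and $h\perp H^2$,
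$$
\|\zeta Su\|_{W^{s,2}}\lesssim\|\zeta'u\|_{W^{s,2}}+\|u\|,\qquad
\|\zeta h\|_{W^{s,2}}\lesssim\|\zeta'\bar Lh\|_{W^{s,2}}+\|\bar Lh\|,
$$
each left side being finite whenever the right side is. This is Kohn's local regularity theorem \cite{Ko1}; see also \cite{Ch1}.
\end{itemize}
Unlabelled norms are $L^2$ norms. By (K1) we can write $u-Su=\bar L^*v$, with $\bar v\perp H^2$ and $\|v\|\lesssim\|u\|$. Applying (K2) to $h=\bar v$, we see that $v$ satisfies the same local estimate as $Su$.

\subsection{The local system}
Let $R=(1-\phi)^{1/2}$. Near $\cA$ we use the coordinates $(x,t,\theta)$ given by
$$
z_1=e^{ix}\big(1-R(x)e^{i\vartheta}\big),\qquad z_2=e^{x/2+i\theta},\qquad t=2\tan\tfrac\vartheta2 .
$$
Then $\cA=\{t=0,\ |x|\le\mu\}$. For small $\delta$ let $U=U_\delta=\{|x|<\mu+\delta,\ |t|<\delta\}$.

Given $x$, we have $0\le\phi\le\phi(x)$ on the interval of length $\phi(x)^{1/N}$ that extends from $x$ towards the origin. Interpolating on this interval between $\phi$ and $\phi^{(N)}$ gives, on $U$,
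\begin{equation}\label{flat}
|\phi'|+\phi''\le C_\eps\,\phi^{1-\eps}\qquad\text{for every }\eps>0 .
\end{equation}

The vector field
$$
Z_\flat=\p_x+\tfrac i2\p_\theta+a\,\p_t,\qquad a=\Big(1+\frac{t^2}4\Big)\Big(\frac{e^{-i\vartheta}}R-1+i\frac{R'}R\Big),
$$
annihilates $z_1$ and $z_2$. So $\bar L=\varrho Z_\flat$ with $\varrho$ smooth and nonvanishing. Direct computation gives $d\sigma=\omega\,dx\,dt\,d\theta$ and $[\Re Z_\flat,\Im Z_\flat]=-\ell\,\p_t$, where
\begin{align*}
\omega&=\tfrac12e^xR\,\big(1+4e^{-x}(\sin\vartheta-R')^2\big)^{1/2}\Big(1+\frac{t^2}4\Big)^{-1},\\
\ell&=\Big(1+\frac{t^2}4\Big)\Big(\frac{1-R\cos\vartheta-2R'\sin\vartheta}{R^2}-(\log R)''\Big).
\end{align*}
As $\log R$ is concave, \eqref{flat} shows that $\ell\ge c_0(t^2+\phi)$ near $\cA$, with $c_0>0$.

From now on adjoints refer to $dx\,dt\,d\theta$. Write $a_t=\p_ta$ and put
$$
X=\Re Z_\flat+\tfrac12\Re a_t,\qquad Y=\Im Z_\flat+\tfrac12\Im a_t,\qquad K=-X+iY .
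$$
The operators $X$ and $Y$ are skew-symmetric. With $\Xi=\omega^{1/2}e^{i(x/2+\theta)}$ we have
$$
Z:=\Xi Z_\flat\Xi^{-1}=X+iY+e,\qquad Z^*=K+\bar e,
$$
where $e=\frac12(1-Z_\flat\log\omega)-\frac12(a_t+i)$. By \eqref{flat},
\begin{equation}\label{small}
|e|+|a_t+i|\lesssim|t|+\phi^{1/2}.
\end{equation}
For $|x|\le\mu$ the formulas reduce to $\ell=t^2/2$ and
\begin{equation}\label{strip}
X=\p_x+X_1,\qquad X_1=-\tfrac{t^2}2\p_t-\tfrac t2,\qquad Y=\tfrac12\p_\theta-t\p_t-\tfrac12 .
\end{equation}
All coefficients are independent of $\theta$. We cut off $a$ and $e$ outside a fixed small neighborhood of $\cA$, so that they are defined on $\bbR^2\times\bbT$ and $|a|\le\frac18$.

Fix $\zeta(x,t)\in C_c^\infty(U_\delta)$ equal to $1$ on $U_{\delta/2}$, and set
$$
F=\zeta\,\Xi u,\qquad G=\zeta\,\Xi Su,\qquad V=\zeta\bar\varrho\,\Xi v .
$$
The equations $\bar LSu=0$ and $Su+\bar L^*v=u$ become
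\begin{equation}\label{sys}
ZG=H_1,\qquad G+Z^*V=F+H_2 ,
\end{equation}
where $H_1,H_2$ are supported in $\supp\nabla\zeta$. We have $\|G\|+\|V\|\lesssim\|u\|$. By (K2), for all $s\ge0$,
\begin{equation}\label{H}
\|H_1\|_{W^{s,2}}+\|H_2\|_{W^{s,2}}\lesssim\|\zeta'u\|_{W^{s,2}}+\|u\|,\qquad\text{with }\zeta'=0\text{ on }U_{\delta/4}.
\end{equation}

\subsection{The main estimate}
Let $D=-i\p_t$, with symbol $\tau$. Put $\Lambda=(1+D^2)^{1/2}$ and $\|w\|_{(s)}=\|\Lambda^sw\|$. Pseudodifferential operators, of class $\Psi^m$, act in $t$ only, with $x$ and $\theta$ as parameters. Define
\begin{align*}
N_s(w)&=\|w\|_{(s)}+\|Xw\|_{(s)}+\|Yw\|_{(s)}+\|tw\|_{(s+1/2)}+\|\phi^{1/2}w\|_{(s+1/2)},\\
E(w)&=\|w\|_{(-1)}+\|\mathbf 1_{(-\infty,0)}(D)w\|_{(1)} .
\end{align*}
If $P\in\Psi^m$, its commutators with $X$ and $Y$ have order $m$, and its commutator with $t$ has order $m-1$. Hence $N_s(Pw)\lesssim N_{s+m}(w)$.

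By \eqref{sys} and Plancherel's theorem, $\|\p_xV\|_{(-1)}+\|\p_\theta V\|_{(-1)}\lesssim\|u\|$. So operators of order $-\infty$ applied to $V$ contribute $O(\|u\|)$ to any $N_s$. We discard such terms without further comment.

\begin{lem}\label{l:basic}
Let $w$ have compact support in $U$, with $w,Kw\in L^2$ and $E(w)<\infty$. Then
\begin{equation}\label{basic}
\|Xw\|^2+\|Yw\|^2+c_0\|tw\|_{(1/2)}^2+c_0\|\phi^{1/2}w\|_{(1/2)}^2\le\|Kw\|^2+CE(w)\|w\| .
\end{equation}
Moreover,
\begin{equation}\label{poinc}
\|w\|\le\frac{2(\mu+\delta)}{\pi}\|Xw\|,\quad
\|w\|_{L^2(|x|>\mu)}\le\delta\|Xw\|,\quad
\|w|_{x=\pm\mu}\|\le\delta^{1/2}\|Xw\| .
\end{equation}
\end{lem}

\begin{proof}
By Friedrichs' lemma we may assume that $w$ is smooth. Since $i[X,Y]=\frac12(\ell D+D\ell)$,
\begin{equation}\label{ident}
\|(\mp X+iY)w\|^2=\|Xw\|^2+\|Yw\|^2\pm\Re\la\ell Dw,w\ra .
\end{equation}
We may replace $D$ by $\Lambda$, because $\|(\Lambda-D)w\|\lesssim E(w)$. Let $\ell_1\ge0$ be a test function equal to $\ell-c_0(t^2+\phi)$ on $U$. Then
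\begin{align*}
\ell_1\Lambda+\Lambda\ell_1&=2\Lambda^{1/2}\ell_1\Lambda^{1/2}+[[\ell_1,\Lambda^{1/2}],\Lambda^{1/2}],\\
t^2\Lambda+\Lambda t^2&=2t\Lambda t+[t,[t,\Lambda]].
\end{align*}
Both double commutators have order $-1$, and $\phi$ commutes with $\Lambda$. This proves \eqref{basic}.

The operator $X-\p_x$ is skew-symmetric for each fixed $x$. So the derivative of $x\mapsto\|w(x,\cdot)\|$ is at most $\|Xw(x,\cdot)\|$ in modulus. This function vanishes at $\pm(\mu+\delta)$, and \eqref{poinc} follows from the Wirtinger and Cauchy--Schwarz inequalities.
\end{proof}

Fix $\chi\in C^\infty(\bbR)$ with $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Fix also $\zeta_1(t)\in C_c^\infty(-\delta,\delta)$ equal to $1$ near $\supp\zeta$. For $0\le r\le\nu$ and $0\le\eps\le1$ define
$$
T_{r,\eps}=\zeta_1m(D),\qquad m(\tau)=\frac{\chi(\tau)\tau^r}{(1+\eps\tau)^r},
$$
and
$$
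B=\kappa(D)\,\bar a_t,\qquad\kappa(\tau)=\frac{r\chi(2\tau)}{1+\eps\tau}.
$$

\begin{lem}\label{l:comm}
For $f$ supported in $\supp\zeta$ and $T=T_{r,\eps}$,
$$
(Z+B^*)Tf=TZf+Qf,\qquad(Z^*-B)Tf=TZ^*f+Q'f ,
$$
where, for each $s$ and uniformly in $r$ and $\eps$,
$$
\|Qf\|_{(s)}+\|Q'f\|_{(s)}\lesssim\|\chi(D)f\|_{(s+r-1)}+\|f\| .
$$
When $\eps=0$ one may take $B=r\bar a_t$.
\end{lem}

\begin{proof}
The symbols $m$ and $\kappa$ have order $r$ and $0$ uniformly, and $\tau m'-\kappa m$ is supported in $[1,2]$. Modulo $\Psi^{r-1}$,
$$
[Z,m(D)]\equiv-a_tDm'(D),\qquad[Z^*,m(D)]\equiv\bar a_tDm'(D).
$$
All terms in the symbol expansions vanish for $\tau<1$. The terms with derivatives of $\zeta_1$ are smoothing on functions supported in $\supp\zeta$.
\end{proof}

\begin{thm}\label{t:main}
Let $0\le s_0<\nu$. If $\delta$ is small enough, then
\begin{equation}\label{main}
\|G\|_{(s)}+N_s(\chi(D)V)\le C_\delta\|u\|_{W^{s,2}}\qquad\text{for }0\le s\le s_0 .
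\end{equation}
\end{thm}

We postpone the proof to Section \ref{s:proof}. When $u$ is smooth, (K2) shows that shrinking $\delta$ changes $G$ and $V$ by test functions. So for smooth $u$ the left side of \eqref{main} is finite for all $s<\nu$, with $\delta$ fixed.

\section{$L^p$ and Sobolev irregularity}\label{s:irr}

We construct the function $u$ of Theorem \ref{t:smooth}. For $h\in L^2(\bbR)$ let $h^\sharp(y)=e^{y/2}\hat h(e^y)$, where $\hat h$ is the unitary Fourier transform. This map is unitary from the functions with positive frequencies onto $L^2(\bbR)$.

On functions of $t$ alone, $Y$ will denote the skew-adjoint operator $-(t\p_t+\frac12)$, as in \eqref{strip}. We have
$$
(Yh)^\sharp=\p_yh^\sharp,\qquad (D^rh)^\sharp=e^{ry}h^\sharp,\qquad X_1=\tfrac t2Y-\tfrac t4 .
$$

Let $c(x)=\mu^{-1/2}\cos\nu x$ for $|x|\le\mu$, and $c(x)=0$ otherwise. This is the first normalized Dirichlet eigenfunction of $[-\mu,\mu]$. Choose a real odd function $k\in C_c^\infty(-\mu,\mu)$ with $-\int kc'=1$. Note that $\int kc=\int cc'=0$.

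Fix $J_0\in C_c^\infty(0,1)$ with $J_0\ge0$ and $\int J_0=1$. For large parameters $M$ and $n$, let $f$ be the Schwartz function with positive frequencies defined by
$$
f^\sharp(y)=e^{-\nu y}J(y),\qquad J(y)=\frac1MJ_0\Big(\frac{y-n}M\Big).
$$
With $\zeta_0\in C_c^\infty(-\frac\delta4,\frac\delta4)$ equal to $1$ near $0$, we set
\begin{equation}\label{u}
F(x,t)=k(x)\zeta_0(t)f(t),\qquad u=F/\Xi\in C^\infty(b\Omega_\beta).
\end{equation}

We shall choose first $M$, then $\delta$, then $n$, and finally let an exponent $r\in[\frac\nu2,\nu)$ increase to $\nu$. \emph{In this section, constants $C$ and $c_1$ are independent of all four parameters. Constants $C'$ may depend on $M$ and $\delta$, but not on $n$ or $r$.} The symbol $o(1)$ refers to $n\to\infty$.

We replace $G,V,H_1,H_2$ by their means in $\theta$, which preserves \eqref{sys}, \eqref{H} and \eqref{main}. From now on we work on $\bbR^2$. Put
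$$
w=T_{r,0}V,\qquad g=T_{r,0}G,\qquad f_r=T_{r,0}(\zeta_0f),\qquad\cE=e^{(\max(0,r-\frac14)-\nu)n}.
$$
The function $f$ is $e^{-\nu n}$ times the $L^2$-normalized dilate $e^{n/2}f_*(e^nt)$ of a fixed Schwartz function $f_*$. Therefore $\|F\|_{W^{s,2}}\le C'e^{(s-\nu)n}$ for $0\le s\le\nu$. Also, $f_r-D^rf=O(e^{-Nn})$ for every $N$, in every Sobolev norm.

By Theorem \ref{t:main} and the remark after it, $g,w,Xw,Yw\in L^2$. Using \eqref{main} with $s=\max(0,r-\frac14)$, we get for small $\delta$
\begin{equation}\label{low}
N_{-1/4}(w)+\|g\|_{(-1/4)}+E(w)\le C'\cE .
\end{equation}

\begin{lem}\label{l:weak}
Let $\psi$ have compact support in $U$, with $\psi,X\psi,Y\psi\in L^2$, and set
$$
\cQ(w,\psi)=\la Kw,K\psi\ra-r^2\la w,\psi\ra+2r\la Yw,\psi\ra .
$$
Then
\begin{equation}\label{weak}
\big|\cQ(w,\psi)-\la kf_r,(K+ir)\psi\ra\big|\le C'\cE\,N_{-1/4}(\psi).
\end{equation}
\end{lem}

\begin{proof}
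Since $u$ is supported in $U_{\delta/4}$, \eqref{H} bounds every Sobolev norm of $H_1$ and $H_2$ by a multiple of $\|u\|$. So Lemma \ref{l:comm} and \eqref{main} give
\begin{equation}\label{conj}
(K+ir)^*g=-e_1g+\cR_1,\qquad g+(K-ir)w=kf_r-e_2w+\cR_2 .
\end{equation}
Here $\|\cR_j\|_{(1/4)}\le C'\cE$, $e_1=e+r(a_t+i)$ and $e_2=\bar e-r(\bar a_t-i)$.

By \eqref{small}, each $e_j$ is the sum of $t$ times a smooth function and of a function of $x$ that is $O(\phi^{1/2})$. Hence
$$
\|\bar e_1\psi\|_{(1/4)}\le C'N_{-1/4}(\psi),\qquad\|e_2w\|_{(1/4)}\le C'\cE .
$$
Since $K+K^*=2iY$, we have $\cQ(w,\psi)=\la(K-ir)w,(K+ir)\psi\ra$. Pair the second equation in \eqref{conj} with $(K+ir)\psi$, and use the first equation and \eqref{low}.
\end{proof}

We now split off the first eigenfunction:
$$
\alpha(t)=\int c(x)w(x,t)\,dx,\qquad w_1=c\,\alpha,\qquad w_2=w-w_1 .
$$
The map $w\mapsto w_1$ is an orthogonal projection that commutes with $D$, $t$ and $Y$, and $Xw_1=c'\alpha+cX_1\alpha$. So $N_{-1/4}(w_j)+E(w_j)\le C'\cE$ for $j=1,2$. In particular $\|t\alpha\|\le C'\cE$. Put
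$$
\Gamma=\|w_2\|+\|Xw_2\|+\|Yw_2\|+\|Y\alpha\| .
$$
For a function $h(t)$ we write $\|h\|_Y=\|h\|+\|Yh\|$. We have $\|X_1h\|_{L^2(|t|<\delta)}\le\delta\|h\|_Y$ and $\|X_1\alpha\|\le\delta\Gamma+C'\cE$. Also, for $|t|<\delta$,
\begin{equation}\label{Kch}
K(ch)=-c'h+c\,(iY-X_1)h .
\end{equation}
By the choice of $k$, it follows that $\la kf_r,(K+ir)(ch)\ra=\la f_r,h\ra$.

\begin{lem}\label{l:ode}
For all $h$ with $\|h\|_Y<\infty$,
\begin{equation}\label{ode}
\big|\la(\nu^2-(Y-r)^2)\alpha-f_r,h\ra\big|\le(C\delta^{1/2}\Gamma+C'\cE)\,\|h\|_Y .
\end{equation}
Consequently,
\begin{equation}\label{Ya}
\|Y\alpha\|\le C\|f_r\|+C\delta^{1/2}\Gamma+C'\cE .
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{weak} to $\psi=c\,\zeta_2h$, where $\zeta_2\in C_c^\infty(-\delta,\delta)$ equals $1$ near $\supp\zeta_1$. Then $N_{-1/4}(\psi)\le C'\|h\|_Y$. On the left of \eqref{weak} the cutoff can be dropped. By \eqref{Kch},
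$$
\la Kw_1,K(ch)\ra=\nu^2\la\alpha,h\ra+\la(iY-X_1)\alpha,(iY-X_1)h\ra .
$$
The last term differs from $\la Y\alpha,Yh\ra$ by at most $(C\delta\Gamma+C'\cE)\|h\|_Y$.

In $\la Kw_2,K(ch)\ra$ the terms that contain $X_1$ are at most $C\delta\Gamma\|h\|_Y$. What remains is
$$
\la(-\p_x+iY)w_2,\ -c'h+icYh\ra ,
$$
integrated over $|x|<\mu$. The two mixed terms cancel after integration by parts, since $c(\pm\mu)=0$. Using $c''=-\nu^2c$ and $\int cw_2\,dx=0$, we are left with
$$
\Big[c'(x)\la w_2(x,\cdot),h\ra\Big]_{x=-\mu}^{x=\mu}.
$$
By \eqref{poinc} this is at most $C\delta^{1/2}\Gamma\|h\|$. Finally $\la w_2,ch\ra=\la Yw_2,ch\ra=0$. This proves \eqref{ode}.

Estimate \eqref{Ya} follows from the spectral theorem for $Y$, because
$$
|\nu^2-(i\xi-r)^2|=|\nu-r+i\xi|\,|\nu+r-i\xi|\ge c_1|\xi|(1+|\xi|).\qedhere
$$
\end{proof}

In the next inequality the remainder $w_2$ appears only on the smaller side.

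\begin{lem}\label{l:key}
If $\delta$ is small, then
\begin{equation}\label{key}
c_1\Gamma^2+\Re\la f_r,\alpha\ra\le(\nu^2-r^2)\|\alpha\|^2+C\|f_r\|^2+C'\cE^2 .
\end{equation}
\end{lem}

\begin{proof}
Take $\psi=w_1-w_2$ in \eqref{weak}. Since $\Re\la Yw,w_1-w_2\ra=0$,
$$
\Re\cQ(w,\psi)=\big(\|Kw_1\|^2-r^2\|\alpha\|^2\big)-\big(\|Kw_2\|^2-r^2\|w_2\|^2\big).
$$
By \eqref{Kch}, $\|Kw_1\|^2\le\nu^2\|\alpha\|^2+C\|Y\alpha\|^2+C'\cE^2$. Therefore
\begin{multline}\label{key0}
\|Kw_2\|^2-r^2\|w_2\|^2+\Re\la f_r,\alpha\ra\\
\le(\nu^2-r^2)\|\alpha\|^2+C\|Y\alpha\|^2+C\|f_r\|\Gamma+C'\cE^2 .
\end{multline}

The second Dirichlet eigenvalue of $[-\mu,\mu]$ is $4\nu^2$. So a function $h(x)$ on this interval that is orthogonal to $c$ satisfies
$$
\|h\|\le\frac1{2\nu}\|h'\|+C\big(|h(\mu)|+|h(-\mu)|\big),
$$
as one sees by subtracting a smooth function orthogonal to $c$ with the same boundary values. Apply this to $w_2(\cdot,t)$, and use $\p_x=X-X_1$ and \eqref{poinc}. We get
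$$
\|w_2\|\le\Big(\frac1{2\nu}+C\delta^{1/2}\Big)\|Xw_2\|+C\delta\big(\|Yw_2\|+\|w_2\|\big).
$$
For small $\delta$ this gives $\nu^2\|w_2\|^2\le\frac12(\|Xw_2\|^2+\|Yw_2\|^2)$. By \eqref{basic},
$$
\|Kw_2\|^2-r^2\|w_2\|^2\ge\tfrac12\big(\|Xw_2\|^2+\|Yw_2\|^2\big)-C'\cE\Gamma .
$$
Insert this in \eqref{key0} and add $\|Y\alpha\|^2$ to both sides. On the right use \eqref{Ya}, and absorb the terms containing $\Gamma$.
\end{proof}

\begin{lem}\label{l:lower}
One can choose $M$, $\delta$ and $n$ so that
\begin{equation}\label{lower}
\liminf_{r\uparrow\nu}\,(\nu-r)\|\alpha\|^2>0,\qquad\Gamma^2\lesssim(\nu-r)\|\alpha\|^2+1 ,
\end{equation}
with an implicit constant independent of $r$.
\end{lem}

\begin{proof}
Let $\mathsf v=(\int cV\,dx)^\sharp$, which does not depend on $r$. Removing the cutoff $\zeta_1$ produces a smoothing error, so
\begin{equation}\label{av}
\|\alpha^\sharp-e^{ry}\mathsf v\|_{L^2(1,\infty)}\le C'e^{-\nu n}.
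\end{equation}
The inverse of $\nu^2-(\p_y-r)^2$ is convolution with $\cG_r(y)=\frac1{2\nu}e^{ry-\nu|y|}$.

First take $r=\frac\nu2$. Now $|\nu^2-(i\xi-r)^2|\ge c_1(1+\xi^2)$, so \eqref{ode} gives
$$
\|\alpha-(\nu^2-(Y-r)^2)^{-1}f_r\|\le C\delta^{1/2}\Gamma+C'\cE .
$$
By \eqref{key}, $\Gamma\le C\|\alpha\|+C\|f_r\|+C'\cE$. For small $\delta$ these two inequalities imply $\Gamma\le C\|f_r\|+C'\cE$. For this value of $r$ we have $\|f_r\|\le(C+o(1))e^{-\nu n/2}$ and $\cE=o(1)e^{-\nu n/2}$. Hence
$$
\big\|e^{\nu y/2}\mathsf v-\cG_{\nu/2}*(e^{-\nu y/2}J)\big\|_{L^2(1,\infty)}\le\big(C\delta^{1/2}+o(1)\big)e^{-\nu n/2}.
$$
Multiplying by $e^{\nu y/2}$, we obtain
\begin{equation}\label{local}
\|e^{\nu y}\mathsf v-\cG_\nu*J\|_{L^2(n,n+M)}\le e^{\nu M}\big(C\delta^{1/2}+o(1)\big).
\end{equation}
The function $\cG_\nu$ is positive and equals $\frac1{2\nu}$ on $[0,\infty)$. Since $J\ge0$ and $\int J=1$, we have $\int J\,(\cG_\nu*J)\ge\frac1{4\nu}$.

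Now let $r\uparrow\nu$, so that $\cE=o(1)$ uniformly in $r$. We have $|\la f_r-D^rf,\alpha\ra|=o(1)$, because $\|\alpha\|_{(-1/4)}\le C'\cE$. Moreover $(D^rf)^\sharp=e^{(r-\nu)y}J$. By \eqref{av} and \eqref{local}, $\la f_r,\alpha\ra$ stays bounded as $r\uparrow\nu$, and
$$
\liminf_{r\uparrow\nu}\Re\la f_r,\alpha\ra\ge\frac1{4\nu}-Ce^{\nu M}\delta^{1/2}-o(1).
$$
Also $\|f_r\|^2\le C/M+o(1)$. So \eqref{key} gives the second claim in \eqref{lower}, as well as
$$
\liminf_{r\uparrow\nu}\,(\nu^2-r^2)\|\alpha\|^2\ge\frac1{4\nu}-\frac CM-Ce^{\nu M}\delta^{1/2}-o(1).
$$
The right side is positive if we take $M$ large, then $\delta$ small, then $n$ large.
\end{proof}

\begin{proof}[Necessary conditions in Theorems \ref{t:L2} and \ref{t:smooth}]
Fix $u$ as in \eqref{u}, with the parameters given by Lemma \ref{l:lower}. Implicit constants may now depend on everything except $r$. Suppose that $Su\in W^{s,p}$ with $\gamma:=s+\frac12-\frac1p\ge\nu$. Then $G\in W^{s,p}(\bbR^2)$.

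Let $h_0$ have positive frequencies and $h_0^\sharp=J_0$. For $b\ge1$ put $\psi_b(x,t)=k(x)e^{b/2}h_0(e^bt)$. Its $t$-frequencies are comparable to $e^b$. Hence $e^{\gamma b}\psi_b$ is bounded in $W^{-s,p'}$ and tends weakly to $0$. Setting $\mathsf g=(\int kG\,dx)^\sharp$, we conclude that
$$
d(b):=e^{\nu b}\la G,\psi_b\ra=e^{\nu b}\int\mathsf g(y)J_0(y-b)\,dy\longrightarrow0\qquad(b\to\infty).
$$

Multiply the second equation in \eqref{conj} by $k(x)$ and integrate in $x$. By \eqref{Kch} the term $(K-ir)w_1$ contributes exactly $\alpha$. Therefore
$$
\|\alpha^\sharp+e^{ry}\mathsf g\|_{L^2(1,\infty)}\lesssim\Gamma+1 .
$$
Average $\alpha^\sharp$ against $e^{-r(y-b)}J_0(y-b)$. This weight has integral comparable to $1$, and $\|\p_y\alpha^\sharp\|\le\Gamma$. The frequencies $\tau\le e$ of $\alpha$ contribute $O(1)$, by \eqref{low}. We get
$$
\|\alpha\|^2\lesssim\int_1^\infty e^{-2(\nu-r)b}|d(b)|^2\,db+\Gamma^2+1 .
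$$
By the second part of \eqref{lower}, the term $\Gamma^2$ can be absorbed when $r$ is close to $\nu$. Since $d(b)\to0$, it follows that $(\nu-r)\|\alpha\|^2\to0$. This contradicts the first part of \eqref{lower}.

So $Su\notin W^{s,p}$, and $S$ is unbounded on $W^{s,p}$, whenever $\gamma\ge\nu$. Since $S$ is self-adjoint and $(s,p)\mapsto(-s,p')$ changes the sign of $\gamma$, it is unbounded for $\gamma\le-\nu$ as well.
\end{proof}

\section{Sobolev regularity}\label{s:reg}

Let $(\xi,\tau,j)$ be dual to $(x,t,\theta)$. Let $\Theta$ be a Fourier multiplier of order $0$ on $\bbR^2\times\bbT$, supported where $|\tau|\le2|(\xi,j)|$, and equal to $1$ where $|(\xi,j)|\ge\max(1,|\tau|)$. The principal symbol of $Z$ is $i\xi-\frac j2+ia\tau$, and $|a|\le\frac18$. So $Z$ is elliptic on the support of $\Theta$, and for $s\ge0$
\begin{equation}\label{ell}
\|\Theta G\|_{W^{s,2}}\lesssim\|H_1\|_{W^{s,2}}+\|G\|,\qquad\|(I-\Theta)G\|_{W^{s,2}}\lesssim\|G\|_{(s)} .
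\end{equation}

Almost every slice $z_2=\mathrm{const}$ of $Su$ belongs to the Hardy space of a disc, so it has no negative Fourier modes in $\vartheta$. The Riesz projection is a pseudodifferential operator whose symbol vanishes for $\tau<0$. Hence
\begin{equation}\label{neg}
\|(I-\chi(D))G\|_{(s)}\lesssim\|u\|\qquad\text{for all }s .
\end{equation}

\begin{proof}[Sufficient condition in Theorem \ref{t:L2}]
Let $0\le s<\nu$. By Theorem \ref{t:main}, \eqref{ell} and \eqref{H}, we have $\|\zeta Su\|_{W^{s,2}}\lesssim\|u\|_{W^{s,2}}$. The part $(1-\zeta)Su$ is controlled by (K2). Duality gives the range $-\nu<s<0$.
\end{proof}

\begin{proof}[Sufficient condition in Theorem \ref{t:smooth}]
Let $u$ be smooth. Then $F,H_1,H_2$ are smooth, and $Su$ is smooth outside $\cA$. For $\chi_0\in C_c^\infty(0,\infty)$ and $\lambda\ge1$ let $P=\zeta_1\chi_0(D/\lambda)$. We write $P'$ for an operator of the same form with a wider cutoff. Call a family of functions \emph{admissible} if its $L^2$ norm is $O(\lambda^{-r})$ for every $r<\nu$.

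\emph{Step 1: localization in $x$.} Let $\varpi=1+\lambda\phi(x)$. By \eqref{flat}, $|\varpi'|\lesssim\lambda^\eps\varpi$ for every $\eps>0$. The commutators of $P$ with $Z$ and $Z^*$ are bounded, commute with $\varpi$, and factor through $P'$ up to $O(\lambda^{-N})$. So \eqref{sys} gives, for $0\le b\le1$ and all $N$,
\begin{equation}\label{dy}
\begin{aligned}
\|Z(\varpi^bPG)\|&\lesssim\lambda^\eps\|\varpi^bP'G\|+\lambda^{-N},\\
\|\varpi^bPG+Z^*(\varpi^bPV)\|&\lesssim\lambda^\eps\|\varpi^bP'V\|+\lambda^{-N}.
\end{aligned}
\end{equation}

We claim that $\varpi^bPG$ and $\varpi^bPV$ are admissible for $b=0,\frac12,1$ and every $\chi_0$. For $b=0$ this is Theorem \ref{t:main}. Assume it for $b$, and let $b'=b+\frac12$. By \eqref{dy} and \eqref{basic}, $(\lambda\phi)^{1/2}\varpi^bPV$ is admissible. Hence so is $\varpi^{b'}PV$.

Next pair $\varpi^{b'}PG+Z^*(\varpi^{b'}PV)$ with $\varpi^{b'}PG$ and integrate by parts. By \eqref{dy}, for every $r<\nu$,
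$$
\|\varpi^{b'}PG\|^2\lesssim\lambda^{-r}\big(\|\varpi^{b'}P'G\|+\lambda^{-r}\big).
$$
Thus a bound $O(\lambda^{-\kappa})$, with $\kappa\le r$, valid for all cutoffs improves to $O(\lambda^{-(\kappa+r)/2})$. Iterating from the trivial bound proves the claim.

\emph{Step 2: localization in $t$.} Let $X^0,Y^0$ be the operators given on all of $U$ by the formulas \eqref{strip}. By \eqref{flat},
$$
Z-(X^0+iY^0)=O(\phi^{1-\eps})\p_t+O(1),\qquad \lambda\phi^{1-\eps}\le\lambda^\eps\varpi .
$$
So by Step 1, $(X^0+iY^0)g$ is admissible, where $g=PG$. Since $S$ commutes with $\p_\theta$, the same holds for all $\theta$-derivatives of $g$, and these are admissible themselves. Identity \eqref{ident} for $X^0,Y^0$ gives
$$
\|X^0g\|^2+\|Y^0g\|^2\le\|(X^0+iY^0)g\|^2+\tfrac12\|tDg\|\,\|tg\| .
$$
As $\|tDg\|\le\|Y^0g\|+\|\p_\theta g\|+\|g\|$, we find that $tDg$ and $\p_xg$ are admissible. The same argument applies to $\p_\theta g$. Using the cutoff $\chi_0(\tau)/\tau$ in place of $\chi_0$, we see that $\lambda tg$ is admissible too.

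\emph{Step 3: conclusion.} Fix $r<\nu$. Sobolev's inequality in $x$ and in $\theta$, and Bernstein's inequality in $t$, give $\|g\|_{L^\infty}\lesssim\lambda^{1/2-r}$. By the Cauchy--Schwarz inequality,
$$
\|g\|_{L^1}\lesssim\lambda^{-1/2}\|(1+\lambda|t|)g\|\lesssim\lambda^{-1/2-r}.
$$
The cutoff $\zeta_1$ only changes $g$ by $O(\lambda^{-N})$. Hence $\|\chi_0(D/\lambda)G\|_{L^p}\lesssim\lambda^{\frac12-\frac1p-r}$.

On the support of $I-\Theta$ the full frequency is comparable to $1+|\tau|$. By Mihlin's theorem,
$$
\|(I-\Theta)\chi_0(D/\lambda)G\|_{W^{s,p}}\lesssim\lambda^{s+\frac12-\frac1p-r}.
$$
If $s+\frac12-\frac1p<\nu$, we can choose $r$ so that these bounds are summable over dyadic $\lambda$. The remaining parts of $G$ are smooth, by \eqref{ell} and \eqref{neg}. As $G$ has compact support, $G\in W^{s,p}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Let $\eta=\sup_U(|e|+|a_t+i|)$, which tends to $0$ with $\delta$ by \eqref{small}. Since $s_0<\nu=\frac\pi{2\mu}$, for small $\delta$ there is $\kappa_0$ such that
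$$
s_0(1+\eta)<\kappa_0<\frac{\pi}{2(\mu+\delta)}-\eta .
$$
For $w$ as in Lemma \ref{l:basic}, the estimates \eqref{basic} and \eqref{poinc} then give
\begin{equation}\label{coer}
\kappa_0\|w\|\le\|Z^*w\|+CE(w),\qquad N_0(w)\lesssim\|Z^*w\|+E(w).
\end{equation}

Let $0\le r\le s\le s_0$, and suppose that
$$
\Sigma:=\|u\|_{W^{s,2}}+\|\chi(D)G\|_{(r-1)}+\|\chi(D)V\|_{(r-1)}
$$
is finite. For $\eps>0$ the operator $T_{r,\eps}$ has order $0$, so $g=T_{r,\eps}G$ and $w=T_{r,\eps}V$ are in $L^2$. By Lemma \ref{l:comm}, \eqref{sys} and \eqref{H},
$$
(Z+B^*)g=h_1,\qquad g+(Z^*-B)w=h_2 ,
$$
where $\|h_1\|+\|h_2\|+E(w)\lesssim\Sigma$ uniformly in $\eps$. In particular $Zg$ and $Z^*w$ are in $L^2$, and Friedrichs' lemma allows us to integrate by parts.

Pair the second equation with $(Z^*+B)w$ and use the first. Taking real parts,
$$
\|Z^*w\|^2-\|Bw\|^2=\Re\la h_2,(Z^*+B)w\ra-\Re\la h_1,w\ra .
$$
Since $0\le\kappa(\tau)\le r$, \eqref{coer} gives
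$$
\|Bw\|\le s_0(1+\eta)\|w\|\le\frac{s_0(1+\eta)}{\kappa_0}\big(\|Z^*w\|+CE(w)\big).
$$
The fraction is less than $1$. It follows that $\|Z^*w\|\lesssim\Sigma$. Then $N_0(w)+\|g\|\lesssim\Sigma$, by \eqref{coer} and the second equation. Letting $\eps\to0$, we obtain
$$
\|\chi(D)G\|_{(r)}+N_r(\chi(D)V)\lesssim\Sigma .
$$

For $r\le1$ we have $\Sigma\lesssim\|u\|_{W^{s,2}}$. Raising $r$ by at most $1$ at each step, we reach $r=s$. The part $(I-\chi(D))G$ is controlled by \eqref{neg}, which does not depend on the present theorem. This proves \eqref{main}.\qed

\section*{Final Remarks}

If $\mathcal N$ denotes the complex Green operator on $(0,1)$-forms, then $S=I-\bar\p_b^{\,*}\mathcal N\bar\p_b$. So Theorem \ref{t:smooth} shows that $\mathcal N$ does not preserve smoothness on $b\Omega_\beta$, for any $\beta>\frac\pi2$. See \cite{HPR} for the general relation between the two operators.

Theorems \ref{t:L2} and \ref{t:smooth} suggest that $S$ is bounded on $W^{s,p}(b\Omega_\beta)$ exactly when $|s+\frac12-\frac1p|<\nu$. We have proved the necessity of this condition for all $p$, and its sufficiency for $p=2$. For $p\ne2$, Theorem \ref{t:smooth} shows that no single smooth function can be a counterexample to sufficiency, but boundedness remains open.

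Our computation of the threshold uses that the density of $d\sigma$ on $\cA$ is an exponential in $x$. We make no claim about other boundary measures.

\begin{thebibliography}{MP3}

\bibitem[Ba]{Ba} D.E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem[B\c S]{BSa} D.E. Barrett and S. \c Sahuto\u glu, \emph{Irregularity of the Bergman projection on worm domains in $\bbC^n$}, Michigan Math. J. \textbf{61} (2012), 187--198.

\bibitem[BC]{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem[BSh]{BSh} H.P. Boas and M.-C. Shaw, \emph{Sobolev estimates for the Lewy operator on weakly pseudoconvex boundaries}, Math. Ann. \textbf{274} (1986), 221--231.

\bibitem[BSt]{BSt} H.P. Boas and E.J. Straube, \emph{Sobolev estimates for the complex Green operator on a class of weakly pseudoconvex boundaries}, Comm. Partial Differential Equations \textbf{16} (1991), 1573--1582.

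\bibitem[Ch1]{Ch1} M. Christ, \emph{Regularity properties of the $\bar\p_b$ equation on weakly pseudoconvex CR manifolds of dimension $3$}, J. Amer. Math. Soc. \textbf{1} (1988), 587--646.

\bibitem[Ch2]{Ch2} M. Christ, \emph{Global $C^\infty$ irregularity of the $\bar\p$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem[CW]{CW} R.R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conf. Ser. in Math. \textbf{31}, Amer. Math. Soc., 1977.

\bibitem[DF]{DF} K. Diederich and J.E. Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem[HPR]{HPR} P.S. Harrington, M.M. Peloso and A.S. Raich, \emph{Regularity equivalence of the Szeg\H o projection and the complex Green operator}, Proc. Amer. Math. Soc. \textbf{143} (2015), 353--367.

\bibitem[Ki]{Ki} C.O. Kiselman, \emph{A study of the Bergman projection in certain Hartogs domains}, Proc. Sympos. Pure Math. \textbf{52}, Part 3 (1991), 219--231.

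\bibitem[Ko1]{Ko1} J.J. Kohn, \emph{Estimates for $\bar\p_b$ on pseudoconvex CR manifolds}, Proc. Sympos. Pure Math. \textbf{43} (1985), 207--217.

\bibitem[Ko2]{Ko2} J.J. Kohn, \emph{The range of the tangential Cauchy--Riemann operator}, Duke Math. J. \textbf{53} (1986), 525--545.

\bibitem[KP]{KP} S.G. Krantz and M.M. Peloso, \emph{Analysis and geometry on worm domains}, J. Geom. Anal. \textbf{18} (2008), 478--510.

\bibitem[LS]{LS} L. Lanzani and E.M. Stein, \emph{On regularity and irregularity of certain holomorphic singular integral operators}, arXiv:1901.03402.

\bibitem[M]{M} A. Monguzzi, \emph{Hardy spaces and the Szeg\H o projection of the non-smooth worm domain $D'_\beta$}, arXiv:1504.00287.

\bibitem[MP1]{MP1} A. Monguzzi and M.M. Peloso, \emph{Sharp estimates for the Szeg\H o projection on the distinguished boundary of model worm domains}, arXiv:1611.07734.

\bibitem[MP2]{MP2} A. Monguzzi and M.M. Peloso, \emph{Regularity of the Szeg\H o projection on model worm domains}, arXiv:1602.02615.

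\bibitem[MP3]{MP3} A. Monguzzi and M.M. Peloso, \emph{(Ir-)regularity of canonical projection operators on some weakly pseudoconvex domains}, Lect. Notes Semin. Interdiscip. Mat. \textbf{15} (2020), 55--73.

\bibitem[St]{St} R.S. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. \textbf{16} (1967), 1031--1060.

\end{thebibliography}

\end{document}
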